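\documentclass[reqno,12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\cH{\mathcal{H}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cN{\mathcal{N}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\bU{\mathbf{U}}
\newcommand{\jap}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Full asymptotic stability of vortices]{Full asymptotic stability of Gross--Pitaevskii vortices under equivariant perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

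\begin{abstract}
For every degree $n\geq1$, we prove that the vortex of the two-dimensional Gross--Pitaevskii equation is asymptotically stable, on the whole plane, within its equivariance class. If the perturbation is small in $H^1\cap L^{7/6}$, the solution converges uniformly to the vortex itself, and the difference scatters in the energy norm to a linear wave which carries all of the excess energy. No spectral hypothesis is made. The proof follows the scheme of Germain, Pusateri and Rousset for mKdV solitons. Decay near the vortex is established first, and the vortex then enters the equation for the radiation only as a localized source which creates no mass.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the large time behavior of solutions of the Gross--Pitaevskii equation
\begin{equation}\label{GP}\tag{GP}
i\partial_t\psi+\Delta\psi=(|\psi|^2-1)\psi,\qquad \psi(0)=\psi_0,\qquad (t,x)\in\R\times\R^2 .
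\end{equation}
For each integer $n\ge1$ it has a stationary solution $\Psi=\rho(r)e^{in\theta}$, the vortex of degree $n$. By \cite{HH,CEQ}, $r^{-n}\rho$ is a smooth positive radial function, and for $r>0$
\begin{equation}\label{rho}
\rho''+\frac{\rho'}r-\frac{n^2}{r^2}\rho+(1-\rho^2)\rho=0,\qquad \rho'>0,\qquad |\partial_r^k(1-\rho)|\lesssim_k\jap r^{-2-k}.
\end{equation}
Our goal is to describe, in the whole plane and as $t\to\infty$, the solutions which start near $\Psi$ and share its symmetry. These \emph{equivariant} solutions have the form
\[
\psi=\Psi\,w(t,r)=(\rho+u(t,r))e^{in\theta}.
\]
Dividing by the vortex, as in \cite{Mi}, turns \eqref{GP} into
\begin{equation}\label{eqw}
i\partial_tw+\rho^{-2}\dv(\rho^2\nabla w)=\rho^2(|w|^2-1)w .
\end{equation}
The vortex has infinite energy, but the excess energy
\begin{equation}\label{energy}
\cE=\int_{\R^2}\mathsf e\,dx,\qquad \mathsf e=\rho^2|\partial_rw|^2+\tfrac12\rho^4(|w|^2-1)^2,
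\end{equation}
is finite and conserved. The density $\mathsf e$ is invariant under $\psi\mapsto e^{i\gamma}\psi$, so it gives no control on the phase itself.

\subsection{Known results}

\subsubsection*{Global well-posedness and asymptotic behavior}
The Cauchy problem is globally well-posed for data of finite energy \cite{Ge}, and also in $\Psi+H^1$ \cite{BS}. Gustafson, Nakanishi and Tsai proved scattering near the constant solution $1$ in dimensions $d\ge4$ \cite{GNT1}, and for localized data in dimension $3$ \cite{GNT3}. Guo, Hani and Nakanishi \cite{GHN} replaced localization by angular regularity in dimension $3$. In the plane, dispersive solutions with prescribed final state were built in \cite{GNT2}, and there are travelling waves of arbitrarily small energy \cite{BGS}.

\subsubsection*{Stability of vortices}
Weinstein and Xin \cite{WX} excluded exponentially growing equivariant modes. Gravejat, Pacherie and Smets \cite{GPS} proved orbital stability of the degree-one vortex without symmetry, and asked whether the vortex, or at least its orbit, is asymptotically stable.

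The works closest to ours are those of Collot, Germain and Pacherie \cite{CGP} and of L\"uhrmann, Schlag and Shahshahani \cite{LSS}. Both treat the \emph{linearized} equivariant problem by a distorted Fourier transform, as a first step towards the nonlinear one. They show that the spectrum is the whole real line, and that a resonance at zero makes the $L^2$ norm grow. In addition, \cite{CGP} excludes embedded eigenvalues and proves that linear solutions with $\jap x^{1+\delta}u_0\in L^2$ decay like $t^{-2/3}$. This is far from integrable, while the nonlinearity is quadratic. The nonlinear problem is announced in \cite{CGP} as future work, and we know of no solution of it in the literature. Asymptotic stability is known for the one-dimensional black soliton \cite{GS} and for the degree-one vortex of the abelian Yang--Mills--Higgs model \cite{LPPSS}.

We go beyond these works in two respects:
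\begin{itemize}
\item[i)] we prove nonlinear asymptotic stability in the equivariant class, for all degrees, with uniform convergence and scattering of the radiation in the energy norm;
\item[ii)] we need only one derivative, and less spatial decay than the linear estimates of \cite{CGP}.
\end{itemize}

\subsection{Main results}
Introduce the Fourier multipliers
\[
H=\sqrt{-\Delta(2-\Delta)},\qquad \Lambda=(2-\Delta)^{-1},\qquad U=\sqrt{-\Delta\Lambda},\qquad \bU f=\Re f+iU\Im f .
\]
The linearization of \eqref{GP} at $1$ is
\begin{equation}\label{lin}
i\partial_tv+\Delta v-2\Re v=0,
\end{equation}
and its solutions are $\bU^{-1}e^{-itH}f$. The first statement concerns the constant solution under a forcing. It is the tool by which we control the radiation emitted by the vortex.

\begin{theorem}[Scattering in the Presence of a Source]\label{thm1}
Let $v\in C([0,\infty);H^1(\R^2))$ be a radial function with $|v|\le3$ which solves
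\begin{equation}\label{forced}
i\partial_tv+\Delta v=(|1+v|^2-1)(1+v)+G .
\end{equation}
Assume that
\begin{gather}
\|v(0)\|_{H^1\cap L^{7/6}}+\|\nabla v\|_{L^\infty_tL^2_x}+\|\jap x^{5/4}G\|_{L^2_tL^2_x}\le\e,\label{hyp1}\\
\int_{\R^2}\Im\big((1+\bar v)G\big)\,dx=0\quad\text{for almost every }t.\label{hyp2}
\end{gather}
If $\e$ is small enough, then $\|v\|_{L^\infty_tL^4_x}+\|v\|_{L^3_tL^6_x}\lesssim\e$. Moreover, with $z=\bU v+\Lambda|v|^2$, the function $e^{itH}z(t)$ converges in $H^{1/2}\cap\dot H^{-5/7}$ as $t\to\infty$.
\end{theorem}

The main result of the paper is the following.

\begin{theorem}[Full Asymptotic Stability of Vortices]\label{thm2}
For every $n\ge1$ there is $\e_n>0$ with the following property. Let $\psi_0$ be equivariant of degree $n$, with
\[
\|\psi_0-\Psi\|_{H^1(\R^2)}+\|\psi_0-\Psi\|_{L^{7/6}(\R^2)}\le\e\le\e_n,
\]
and let $\psi\in\Psi+C(\R;H^1)$ be the solution of \eqref{GP}. Then:
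\begin{itemize}
\item The perturbation obeys the global bounds
\begin{equation}\label{main1}
\|\psi-\Psi\|_{L^\infty_{t,x}\cap L^3_tL^6_x}+\|\nabla(\psi-\Psi)\|_{L^\infty_tL^2_x}+\|\jap x^{-2}(\psi-\Psi)\|_{L^2_tH^1_x}\lesssim\e .
\end{equation}
\item As $t\to\infty$, $\psi(t)-\Psi$ tends to $0$ in $L^\infty(\R^2)$ and in $H^1_{\rm loc}(\R^2)$.
\item There is a radial solution $v_+\in C(\R;L^4)$ of \eqref{lin}, with $\nabla v_+,\Re v_+\in C(\R;L^2)$, such that
\begin{equation}\label{main2}
\big\|\nabla\big(e^{-in\theta}(\psi(t)-\Psi)-v_+(t)\big)\big\|_{L^2}+\big\||\psi(t)|^2-|\Psi|^2-2\Re v_+(t)\big\|_{L^2}\longrightarrow0
\end{equation}
as $t\to\infty$. Its energy is $\|\nabla v_+\|_{L^2}^2+2\|\Re v_+\|_{L^2}^2=\cE$.
\end{itemize}
The same holds as $t\to-\infty$, with another linear wave $v_-$.
\end{theorem}

\begin{remark}
The hypothesis holds for perturbations which are small in $H^1\cap L^1$, hence for those which are small in $H^1$ and in $\jap x^{-1-\delta}L^2$. The exponent $7/6$ may be replaced by any $p\in[1,6/5)$. The limit is $\Psi$ itself, with no phase shift.
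\end{remark}

\begin{remark}
The symmetry is used throughout, and we claim nothing for general perturbations. For $n\ge2$ the vortex is expected to be unstable without symmetry. Decay is quantified by the space-time norms in \eqref{main1}; we do not prove a pointwise rate in time.
\end{remark}

\subsection{Ideas of the proof}
The plan is that of Germain, Pusateri and Rousset \cite{GPR}. Since the radiation runs away from the mKdV soliton, they prove decay near the soliton first, by a virial argument and a linear estimate, before knowing anything about dispersion. They then regard the perturbation as a solution of the equation without soliton, driven by a known localized source. That source is an exact derivative, which protects the low frequencies, and a resonance analysis with the ordinary Fourier transform finishes the proof. The same separation occurs here, because the vortex is at rest and all linear waves have speed at least $\sqrt2$.

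\subsubsection{Scattering with a source}
The variable $z$ is the normal form of Gustafson, Nakanishi and Tsai \cite{GNT2,GNT3}. As in \cite{GHN}, the cubic terms are handled by Strichartz estimates improved by symmetry. In the plane this fails for the quadratic terms, and we use the space-time resonance dichotomy of \cite{GMS}. Three radial waves interact through the triangle formed by their frequencies. Unless the triangle is almost flat, they meet only near the origin, and local energy decay applies. If it is almost flat, the strict convexity of $H$ makes the interaction oscillate in time. We carry this out in the $U^p$ and $V^p$ spaces of Koch and Tataru \cite{HHK}, which were used near solitons in \cite{KM}.

\subsubsection{Asymptotic stability of vortices}
We first show that $\jap r^{-3/2}\mathsf e$ is integrable in space-time. This combines a large scale virial identity with a linear estimate, in the spirit of \cite{KMM,CDM}. The usual Morawetz correction involves the phase, and has the wrong sign in dimension two. We build ours from the mass contained in a disc instead.

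Next we fill in the core of the vortex, in a way which preserves the total mass exactly. The resulting function solves \eqref{forced}, and \eqref{hyp2} plays the role of the derivative structure in \cite{GPR}. Theorem \ref{thm1} gives scattering with a loss of half a derivative. We recover this loss by subtracting the part of the wave which does not see the source, a variant of the splitting of Mizumachi \cite{Miz} used in \cite{GPR}.

\subsubsection{Organization of the paper}
Theorem \ref{thm1} is proved in Section \ref{sec2}. Local energy decay is proved in Section \ref{sec31}, and Theorem \ref{thm2} in Section \ref{sec32}. The appendix contains the definitions of the spaces $\cU^p,\cV^p$ and three auxiliary lemmas.

\subsection{Notations}
Constants may depend on $n$. Radial functions are viewed as functions on $\R^2$, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\R^2)$. In mixed norms the time variable comes first. For a complex function $f$ we write $f=f_1+if_2$ with $f_1,f_2$ real. We denote by $P_a$, $a\in2^{\mathbb Z}$, radial Littlewood--Paley projections, and $P_{>N}=\sum_{a>N}P_a$. We fix
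\[
s=\tfrac57\in\big(\tfrac23,\tfrac34\big),\qquad \|f\|_{\cH^\sigma}=\big\||\xi|^{-s}\jap\xi^{s+\sigma}\hat f\big\| ,
\]
and note that $L^{7/6}\subset\dot H^{-s}$. The space $H^1_n$ consists of the radial $f$ with $fe^{in\theta}\in H^1$, with norm $\|f\|+\|\partial_rf\|+\|f/r\|$.

Finally, $\chi$ and $g$ are fixed smooth nonnegative radial functions. The function $\chi\le1$ vanishes for $r\le1$ and equals $1$ for $r\ge2$. The function $g$ is supported in $\{2<r<3\}$, and $\int g\,dx=1$.

\section{Stability of the constant solution}\label{sec2}

\subsection{Linear and multilinear estimates}
The symbol $H(k)=k\sqrt{2+k^2}$ satisfies $H'\sim\jap k$ and $H''\sim k/\jap k$ for $k>0$. We use the Strichartz estimate of \cite{GNT1,GNT2}, which needs no symmetry:
\begin{equation}\label{str}
\|e^{-itH}f\|_{L^3L^6}\lesssim\|f\| .
\end{equation}
If $f$ is radial, $e^{-itH}f$ is a constant multiple of $\int_0^\infty e^{-itH(k)}J_0(kr)\hat f(k)k\,dk$. Since $|J_0^{(j)}(y)|\lesssim\min(1,y^{-1/2})$, Plancherel's theorem in $t$ gives, for each $r>0$,
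\begin{equation}\label{planch}
\|\partial_r^je^{-itH}f(r)\|_{L^2_t}^2\lesssim\int_0^\infty\min\Big(1,\frac1{kr}\Big)\frac{k^{2j+2}}{\jap k}|\hat f(k)|^2dk,\qquad j=0,1,2 .
\end{equation}
To a radial $f$ we associate the function $f^\natural$ on $\R$ whose Fourier transform is $k^{1/2}\hat f(k)\mathbf 1_{k>0}$. This map is a multiple of an isometry, and it turns $H$ into the multiplier $H(k)$.

\begin{lemma}[Linear Estimates]\label{lemlin}
Let $z$ be radial, with frequencies $|\xi|\sim a$ and $\|z\|_{\cU^{8/3}}\le1$. Then, for any interval $I\subset\R$,
\begin{equation}\label{L12}
\|z^\natural\|_{L^{8/3}L^2(I)}\lesssim\big(|I|/\jap a\big)^{3/8},\qquad \|z^\natural\|_{L^4L^\infty}\lesssim\big(\jap a/a\big)^{1/4},
\end{equation}
and if $a\le1$,
\begin{equation}\label{L3}
\|z\|_{L^3L^6}\lesssim a^{1/3}(1+|\log a|).
\end{equation}
Consequently, for all radial $z\in C([0,T);\cH^{1/2})$,
\begin{equation}\label{L4}
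\|\bU^{-1}z\|_{L^\infty L^4\cap L^3L^6}\lesssim\|z\|_{\cV^2(\cH^{1/2})}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lemUV}(ii), it suffices to prove \eqref{L12} and \eqref{L3} for $z=e^{-itH}f$ with $\|f\|=1$. Plancherel's theorem in $t$ gives $\|z^\natural(\cdot,y)\|_{L^2_t}\lesssim\jap a^{-1/2}$ for each $y$. Integrating over $I$ and interpolating with $L^\infty L^2$ yields the first bound in \eqref{L12}. By van der Corput's lemma, the one-dimensional kernel at frequency $a$ is $O((|t|a/\jap a)^{-1/2})$. The $TT^*$ argument then gives the second bound.

Let $a\le1$. For dyadic $R>1/a$ let $\mathcal C_R=\{R/2<r\le R\}$, and let $\mathcal C_{1/a}=\{r\le1/a\}$. By \eqref{planch}, $z$ and $a^{-1}\partial_rz$ are $O(R^{1/2})$ in $L^2L^2(\mathcal C_R)$, hence $O(R^{1/3})$ in $L^3L^2(\mathcal C_R)$. The Sobolev inequality, in the variable $r$ on the annuli and in two variables on the disc, gives
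\[
\|z\|_{L^3L^6(\mathcal C_R)}\lesssim(a/R)^{1/3}\big\||z|+a^{-1}|\partial_rz|\big\|_{L^3L^2(\mathcal C_R)}\lesssim a^{1/3}.
\]
For $y\gtrsim1$ we have $J_0(y)=y^{-1/2}\sum_\pm e^{\pm iy}j_\pm(y)$, where $j_\pm$ are symbols of order zero. Hence $|z(t,r)|\lesssim r^{-1/2}\|z^\natural(t)\|_{L^\infty}$ when $ar\gtrsim1$. On the annuli, H\"older's inequality therefore gives
\[
\|z\|_{L^3L^6(\mathcal C_R)}\le\|z\|_{L^2L^2(\mathcal C_R)}^{1/3}\|z\|_{L^4L^\infty(\mathcal C_R)}^{2/3}\lesssim(aR)^{-1/6}.
\]
Summing the smaller of the two bounds over $R$ proves \eqref{L3}.

The $L^3L^6$ part of \eqref{L4} follows from Lemma \ref{lemUV}(i), \eqref{L3} and \eqref{str}, since $\sum_{a\le1}a^{s-2/3}(1+|\log a|)$ and $\sum_{a\geq1}a^{-1/2}$ converge. For the $L^4$ part, note that $\bU^{-1}$ maps $\cH^{1/2}$ into $\dot H^{1/2}\subset L^4$.
\end{proof}

\begin{lemma}[Trilinear Estimate]\label{lemtri}
For $j=1,2,3$ let $z^{(j)}$ be radial and compactly supported in time, with frequencies $|\xi|\sim a_j$ and $\|z^{(j)}\|_{\cU^{8/3}}\le1$. Let $f^{(j)}$ be $z^{(j)}$ or its conjugate. Let $m$ be $1$, or the cosine of the angle between two of the vectors $\xi_j$. Then, with $a=\max a_j$ and $b=\min a_j$,
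\[
\Big|\int_\R\int_{\xi_1+\xi_2+\xi_3=0}m\prod_j\widehat{f^{(j)}}(t,\xi_j)\Big|\lesssim
\begin{cases}a^{-3/4}b^{-1/4},&a\le1,\\[2pt] b^{-1/4}\min\big\{a^{-3/8},\,a^{-3/4}(\jap b/b)^{1/4}\big\},&a\ge1.\end{cases}
\]
\end{lemma}

\begin{proof}
Let $k_j=|\xi_j|$ and $d_j=k_1+k_2+k_3-2k_j\geq0$. The area $\mathsf A$ of the triangle with sides $k_j$ satisfies $16\mathsf A^2=(d_1+d_2+d_3)d_1d_2d_3$. The image of the measure $d\xi_1d\xi_2$ in the variables $k$ is $2\pi k_1k_2k_3\mathsf A^{-1}dk$. With $\zeta_j=(f^{(j)})^\natural$, the integral is thus a multiple of
\[
\int_\R\int_{d_1,d_2,d_3>0}\frac{m\sqrt{k_1k_2k_3}}{\mathsf A}\prod_j\hat\zeta_j(t,k_j)\,dk\,dt .
\]
Insert smooth dyadic cutoffs to $d_j\sim D_j$, and call $\sigma$ the localized symbol. After relabelling, $D_1\ge D_2\ge D_3=:1/R$. Each $k_j$ is half the sum of the two $d_i$ with $i\neq j$, so
\[
k_1\sim D_2\sim b,\qquad k_2\sim k_3\sim D_1\sim a .
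\]
Only the sum over $R$ has more than $O(1)$ terms.

We have $1+\cos\angle(\xi_i,\xi_j)=d_id_j/(2k_ik_j)$. All factors of the symbol are therefore built from powers of the $d_j$ and of their sums, and
\[
|\partial_d^\alpha\sigma|\lesssim R^{1/2}D_1^{-\alpha_1}D_2^{-\alpha_2}D_3^{-\alpha_3}.
\]
Hence $\sigma=\int_{\R^3}K(y)e^{iy\cdot d}dy$ with $|K(y)|\lesssim R^{1/2}\prod_jD_j\jap{D_jy_j}^{-2}$. The contribution of $\sigma$ is a multiple of
\[
\mathcal T_R=\iint K(y)\,\zeta_1(t,y_2+y_3-y_1)\,\zeta_2(t,y_1+y_3-y_2)\,\zeta_3(t,y_1+y_2-y_3)\,dy\,dt .
\]
Fix $y_1,y_2$, cut the $y_3$ axis into intervals of length $R$, and apply H\"older's inequality. For any permutation $(i,j,l)$ of $(1,2,3)$, this gives
\begin{equation}\label{holder}
|\mathcal T_R|\lesssim R^{-1/2}\sup_{|I|=R}\|\zeta_i\|_{L^{8/3}L^2(I)}\ \sup_{|I|=R}\|\zeta_j\|_{L^{8/3}L^2(I)}\ \|\zeta_l\|_{L^4L^\infty}.
\end{equation}
Whatever $i$ is, one of the other two factors has frequency $\sim a$. Choosing the better order for $j,l$ and using \eqref{L12}, we bound the product of the last two norms by
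\[
CR^{3/8}\Theta,\qquad \Theta=\min\big\{(\jap a/a)^{1/4},\ \jap a^{-3/8}(\jap b/b)^{1/4}\big\}.
\]
Set $\Omega=a^2b/\jap a$ and $R_*=\jap a/\Omega$, and let $C_0$ be a large constant.

\smallskip\noindent{\it Case 1: $R\le C_0R_*$.} Take $i=3$. The first norm in \eqref{holder} is $O((R/\jap a)^{3/8})$.

\smallskip\noindent{\it Case 2: $R>C_0R_*$.} On the support of $\sigma$,
\[
H(k_3)-H(k_1)-H(k_2)=\int_0^{k_1}\!\!\int_0^{k_2}H''(p+p')\,dp'\,dp+O(\jap a/R)\gtrsim\Omega .
\]
It follows that $|\pm H(k_1)\pm H(k_2)\pm H(k_3)|\gtrsim\Omega$ for all choices of signs. So, for small $c>0$, $\mathcal T_R$ vanishes when every $z^{(j)}$ is replaced by $Q_{\le c\Omega}z^{(j)}$. There remain three terms. In each of them one factor carries $Q_{>c\Omega}$, and the others carry $Q_{\le c\Omega}$ or nothing. Take for $i$ the index of the former. By Lemma \ref{lemUV}(iv), the other two factors still satisfy \eqref{L12}, and the first norm in \eqref{holder} is $O(\Omega^{-3/8})=O((R_*/\jap a)^{3/8})$.

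\smallskip
In both cases $|\mathcal T_R|\lesssim R^{-1/8}\min(R,R_*)^{3/8}\jap a^{-3/8}\Theta$. The sum over dyadic $R$ is $O(R_*^{1/4}\jap a^{-3/8}\Theta)$, which gives the stated bound.
\end{proof}

\subsection{The normal form and the source}
Let $v$ be as in Theorem \ref{thm1}. Put $\nu=2v_1+|v|^2$ and $\Gamma=\Im((1+\bar v)G)$. Equation \eqref{forced} and the local balance of mass read
\begin{gather*}
\partial_tv_1=-\Delta v_2+\nu v_2+G_2,\qquad \partial_tv_2=\Delta v_1-\nu-\nu v_1-G_1,\\
\partial_t\nu=-2\Delta v_2-2\dv(v_1\nabla v_2-v_2\nabla v_1)+2\Gamma .
\end{gather*}
Let $q=\Lambda|v|^2$. Then $z_1=v_1+q=\Lambda(\nu-\Delta v_1)$ and $z_2=Uv_2$. Combining the three equations, we find
\[
\partial_tz+iHz=\cN+S,
\]
where
\begin{align*}
\cN&=-4\Lambda\dv(v_1\nabla v_2)-2iU(v_1^2)+U^2(|v|^2v_2)-iU(|v|^2v_1),\\
S&=2\Lambda\Gamma+U^2G_2-iUG_1 .
\end{align*}
Accordingly we split $z=z^\flat+z^\sharp$, with
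\[
z^\flat(t)=e^{-itH}z(0)+\int_0^te^{-i(t-t')H}\cN\,dt',\qquad z^\sharp(t)=\int_0^te^{-i(t-t')H}S\,dt'.
\]

\begin{lemma}[Localized Sources]\label{lemsource}
For any $F$, not necessarily radial, and $0\le\sigma\le1$,
\begin{equation}\label{kato}
\sup_t\Big\|\int_0^te^{\pm it'H}F\,dt'\Big\|_{H^{\sigma+1/2}}\lesssim\|\jap xF\|_{L^2H^\sigma}.
\end{equation}
Under \eqref{hyp1}--\eqref{hyp2}, $z^\sharp$ is continuous with values in $\cH^{1/2}$, and
\begin{equation}\label{sharp}
\|z^\sharp\|_{\cV^2(\cH^{1/2})}+\|\langle\bU^{-1}z^\sharp,g\rangle\|_{L^2_t}\lesssim\e .
\end{equation}
\end{lemma}

\begin{proof}
The Fourier transform of $\int_Ie^{\pm itH}F\,dt$ is the restriction to $\tau=\mp H(|\xi|)$ of the space-time Fourier transform of $\mathbf 1_IF$. The trace inequality $\|\hat f\|_{L^2(|\xi|=k)}\lesssim\|\jap xf\|$ and the change of variables $d\tau\sim\jap kdk$ give \eqref{kato} for $\sigma=0$. Differentiation and interpolation give the other cases.

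For radial $f$, the Cauchy--Schwarz inequality and the bounds on $J_0$ show that
\[
|\hat f(k)|\lesssim\jap k^{-1/2}\|\jap x^{5/4}f\|,\qquad|\hat f(k)-\hat f(0)|\lesssim k^{1/4}\|\jap x^{5/4}f\| .
\]
We have $|\Gamma|\le4|G|$, and $\int\Gamma\,dx=0$ by \eqref{hyp2}. The space-time Fourier transform of $\mathbf 1_IS$ is therefore bounded by $\min(k^{1/4},k^{-1/2})\kappa(\tau)$, with $\|\kappa\|_{L^2}\lesssim\|\jap x^{5/4}G\|_{L^2(I;L^2)}$. Since $s<3/4$,
\[
\Big\|\int_Ie^{itH}S\,dt\Big\|_{\cH^{1/2}}^2\lesssim\int_0^\infty\kappa(-H(k))^2\jap k\,dk\lesssim\|\jap x^{5/4}G\|^2_{L^2(I;L^2)} .
\]
This proves continuity. Summing over disjoint intervals gives the $\cV^2$ bound.

The real and imaginary parts of $\langle\bU^{-1}z^\sharp(t),g\rangle$ are bounded by expressions
\[
\Big|\int_0^tK(t',t-t')\,dt'\Big|,\qquad K(t',\tau)=\int_0^\infty e^{-i\tau H(k)}\hat S(t',k)\alpha(k)\,dk,
\]
where $\alpha$ is a multiple of $k\hat g(k)$ or of $\sqrt{2+k^2}\,\hat g(k)$. The functions $\hat\Gamma,\hat G_1,\hat G_2$ belong to $H^{5/4}(\R^2)$, so their traces on a line belong to $H^{3/4}(\R)$. Since $\hat S(t',0)=0$, the function $\mathbf 1_{k>0}\hat S(t',k)$ belongs to $H^{3/4}(\R)$ as well.

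The map $k\mapsto H(k)$ is a smooth diffeomorphism of $\R$, and $\alpha$ is a Schwartz function. Thus $h\mapsto(\alpha h/H')\circ H^{-1}$ is bounded on $L^2$ and on $H^1$, hence on $H^{3/4}$. We obtain
\[
\|\jap\tau^{3/4}K(t',\tau)\|_{L^2_\tau}\lesssim\|\jap x^{5/4}G(t')\|.
\]
By Cauchy--Schwarz, $|\int_0^tK(t',t-t')dt'|^2\lesssim\int_0^t\jap{t-t'}^{3/2}|K(t',t-t')|^2dt'$. Integrating in $t$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
We prove the more precise bound
\begin{equation}\label{boot}
X:=\|z^\flat\|_{\cV^{8/5}(\cH^1)}+\|v\|_{L^\infty L^4\cap L^3L^6}\lesssim\e .
\end{equation}
Together with \eqref{sharp} it implies the theorem, because a function of bounded $2$-variation has a limit at infinity.

Let $X(T)$ be the same quantity on $[0,T)$. Since $v$ is bounded and belongs to $C([0,\infty);H^1)$, we have $\cN\in L^\infty_{\rm loc}\cH^1$. Hence $X(T)$ is finite and continuous. Moreover $X(0+)\lesssim\e$ by \eqref{hyp1}. It thus suffices to prove $X(T)\lesssim\e+\delta^2$ whenever $\delta:=\e+X(T)\le1$.

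We have $\|q\|_{L^4}\lesssim\|v\|_{L^4}^2$ and $\|q\|_{L^6}\lesssim\|v\|_{L^4}\|v\|_{L^6}$. As $v=\bU^{-1}z-q$, the estimates \eqref{L4} and \eqref{sharp} give
\[
\|v\|_{L^\infty L^4\cap L^3L^6}\lesssim\e+\|z^\flat\|_{\cV^{8/5}(\cH^1)}+\delta^2 .
\]
Let $\mathfrak m=|\nabla|^{-s}\jap\nabla^{s+1}$. By Lemma \ref{lemUV}(iii), it remains to show that
\begin{equation}\label{dual}
\Big|\int_0^T\langle\mathfrak m\cN,\phi\rangle\,dt\Big|\lesssim\delta^2
\end{equation}
for every radial $\cU^{8/3}$ atom $\phi$ supported in $[0,T)$. Write $\cN=\cN^{(2)}+\cN^{(3)}$, where
\begin{align*}
\cN^{(2)}&=-4\Lambda\dv(z_1\nabla U^{-1}z_2)-2iU(z_1^2),\\
\cN^{(3)}&=4\Lambda\dv(q\nabla v_2)+2iU\big(q(2v_1+q)\big)+U^2(|v|^2v_2)-iU(|v|^2v_1).
\end{align*}

\smallskip\noindent\underline{\it Contribution of $\cN^{(3)}$.}
The multipliers $\mathfrak m\Lambda\nabla$ and $\mathfrak mU\Lambda$ are bounded on $L^2$, so they map atoms to bounded multiples of atoms. Also $\mathfrak mU=\mathfrak mU\Lambda(2-\dv\nabla)$. By \eqref{str}, it is enough to bound in $L^1L^2+L^{3/2}L^{6/5}$ the function $q\nabla v_2$, the functions $q(2v_1+q)$ and $|v|^2v$, and the gradients of the last two. From \eqref{hyp1} and the definition of $\delta$,
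\[
\|q\|_{L^{3/2}W^{1,3}}+\||v|^2\|_{L^{3/2}L^3}\lesssim\delta^2,\qquad\|(v,q)\|_{L^3L^6}+\|\nabla(v,q)\|_{L^\infty L^2}\lesssim\delta .
\]
Now $L^{3/2}L^3\cdot L^3L^6\subset L^1L^2$ and $L^{3/2}L^3\cdot L^\infty L^2\subset L^{3/2}L^{6/5}$. This contribution is therefore $O(\delta^3)$.

\smallskip\noindent\underline{\it Contribution of $\cN^{(2)}$.}
Localize the two inputs at frequencies $a_1,a_2$, and $\phi$ at frequency $a_3$. Let $a$ and $b$ be the largest and the smallest of these. By \eqref{sharp} and Lemma \ref{lemUV}(i),
\[
\|P_{a_j}z\|_{\cU^{8/3}}\lesssim\min(a_j^s,a_j^{-1/2})\,\delta.
\]
Apart from a cosine, the symbols in $\mathfrak m\cN^{(2)}$ are products of radial multipliers, of total size $O(\min(1,a_3)^{1-s}\jap a)$. We absorb these into the three functions and apply Lemma \ref{lemtri}. The two largest frequencies are comparable, so each piece is bounded by $C\delta^2$ times an entry of the table
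\[
\begin{array}{c|c|c}
&a_1\sim a_2\sim a,\ \ a_3\sim b&a_3\sim\max(a_1,a_2)\sim a\\ \hline
a\le1\rule{0pt}{14pt}&a^{2s-3/4}\,b^{3/4-s}&a^{1/4}\,b^{s-1/4}\\[3pt]
a\ge1&a^{-3/8}\min(b^{3/4-s},b^{-1/4})&a^{-1/4}\min(b^{s-1/2},b^{-3/4})
\end{array}
\]
All four entries are summable over dyadic $b\le a$, because $1/2<s<3/4$. This proves \eqref{dual}, hence \eqref{boot} and Theorem \ref{thm1}. \qed

\subsection{Local decay}
We shall need more information on the part of the solution which does not come from the source,
\[
W:=v-\bU^{-1}z^\sharp=\bU^{-1}z^\flat-q .
\]
Let $N(v)=(2v_1+|v|^2)(1+v)-2v_1$. Since $2\Lambda+U^2=1$, we have $S=\bU(-iG)+2\Lambda\Im(\bar vG)$. Therefore
\begin{equation}\label{eqW}
i\partial_tW+\Delta W-2W_1=N(v)-2i\Lambda\Im(\bar vG),\qquad W(0)=v(0).
\end{equation}

\begin{proposition}\label{propW}
Under the assumptions of Theorem \ref{thm1},
\[
\|\jap x^{-2}W\|_{L^2L^2}+\|\jap x^{-1}\nabla W\|_{L^2L^2}+\|\chi'\partial_rW\|_{L^2H^{1/2}}+\|\langle v,g\rangle\|_{L^2_t}\lesssim\e .
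\]
\end{proposition}

\begin{proof}
Let $\omega=U^{-1}e^{-itH}f$ with $f$ radial. By \eqref{planch} and $s>1/2$,
\[
\|\omega(r)\|_{L^2_t}\lesssim\|f\|_{\cH^0},\qquad\|\partial_r^j\omega(r)\|_{L^2_t}\lesssim r^{-1/2}\|f\|_{H^{j-1/2}}\quad(j=1,2).
\]
The first three norms in the statement, evaluated on $\omega$, are thus $O(\|f\|_{\cH^1})$; for the third one we interpolate between $j=1$ and $j=2$. The same holds without the factor $U^{-1}$. By \eqref{boot} and Lemma \ref{lemUV}(i), $z^\flat$ is $O(\e)$ in $\cU^2(\cH^1)$. These bounds therefore transfer to $\bU^{-1}z^\flat$.

Next, $v$ is $O(\e)$ in $L^\infty L^6$ by the Gagliardo--Nirenberg inequality. So $\|q\|_{L^2W^{2,3}}\lesssim\|v\|_{L^4L^6}^2\lesssim\e^2$, which controls the three norms of $q$. The bound on $\langle v,g\rangle$ follows from the first bound on $W$ and from \eqref{sharp}.
\end{proof}

\section{Stability of vortices}\label{sec3}

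The difference $\psi-\Psi$ solves a Schr\"odinger equation whose right-hand side is a cubic polynomial without constant term, with coefficients bounded together with all their derivatives. Its $H^1$ solutions are global \cite{BS}. By the standard subcritical theory they depend continuously on the data, and they preserve equivariance and higher Sobolev regularity. We may therefore derive all identities for $H^\infty$ solutions, for which $w$ is smooth, and extend them by density. By time reversal we consider only $t\ge0$.

The first part of the argument needs no spatial decay.

\begin{theorem}[Local Energy Decay]\label{thm3}
Let $\psi\in\Psi+C(\R;H^1)$ be an equivariant solution with $\cE\le\e^2$. If $\e$ is small enough, then
\[
\int_0^\infty\int_{\R^2}\jap r^{-3/2}\,\mathsf e\,dx\,dt\lesssim\e^2 .
\]
\end{theorem}

The radial Sobolev inequality, applied to $|w|-1$, gives a bound which we use repeatedly:
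\begin{equation}\label{radsob}
\big||w|^2-1\big|\lesssim\e\,r^{-1/2},\qquad r\ge1 .
\end{equation}
In the region $r\geq1$ we may thus write $w=he^{i\varphi}$ with $h>0$. We set $\eta=|w|^2-1$, $p=\partial_r\varphi$, $m=r\rho^2$ and $M=\int_0^r\eta\,m\,dr'$. By \eqref{eqw}, for $r\ge1$,
\begin{equation}\label{hydro}
\partial_tM=-2mh^2p,\qquad\partial_t\varphi=-p^2-\rho^2\eta+\frac{(mh_r)_r}{mh}.
\end{equation}

\subsection{Proof of Theorem \ref{thm3}}\label{sec31}

\subsubsection*{Step 1: A linear estimate}
Define
\[
D=\partial_r-\rho'/\rho,\qquad L_-=D^*D=-\Delta+Y,\qquad L_+=L_-+2\rho^2,
\]
where $Y=n^2r^{-2}+\rho^2-1=\Delta\rho/\rho$. By \eqref{rho}, $Y=O(r^{-4})$ at infinity and $|rY'+2Y|\lesssim\jap r^{-4}$. Let $\chi_B=1-\chi(\cdot/B)$. In this step $f=(f_1,f_2)$ is a pair of \emph{complex} functions, and
\[
\|f\|_*^2=\|Df_1\|^2+2\|\rho f_1\|^2+\|Df_2\|^2 .
\]
Lemma \ref{lemhardy} gives $\|f_1\|_{H^1_n}\lesssim\|f\|_*$.

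\begin{proposition}\label{proplin}
Let $B\ge1$, $\lambda\in\R$ and $\beta\in\mathbb C$. Suppose that $f_1/\rho$ and $f_2/\rho$ are smooth, radial and supported in $r\le2B$, and that
\[
i\lambda f_1-L_-f_2=F_1,\qquad i\lambda f_2+L_+f_1=F_2+\beta\chi_B\rho .
\]
Then $\|f\|_*\le CB(\|F_1\|+\|F_2\|+|\beta|)$, with $C$ independent of $B$ and $\lambda$.
\end{proposition}

\begin{proof}
Let $\ell(f)=\int gf/\rho\,dx$, $f^\circ=f-\ell(f)\rho$ and $\cA f=r\partial_rf^\circ+\frac12f$. The real part of $\langle i\lambda f_1,\cA f_2\rangle+\langle f_1,\cA(i\lambda f_2)\rangle$ is zero. Hence
\begin{equation}\label{linvir}
\Re\langle L_-f_2,\cA f_2\rangle-\Re\langle f_1,\cA L_+f_1\rangle=-\Re\langle F_1,\cA f_2\rangle-\Re\langle f_1,\cA(F_2+\beta\chi_B\rho)\rangle .
\end{equation}
We use $L_-\rho=0$ and integrate by parts, to get
\begin{align*}
\Re\langle L_-f_2,\cA f_2\rangle&=\tfrac12\|Df_2\|^2-\tfrac12\int(rY'+2Y)|f_2^\circ|^2dx,\\
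-\Re\langle f_1,\cA L_+f_1\rangle&=\tfrac32\|Df_1\|^2+\|\rho f_1\|^2-\tfrac12\int(rY'+2Y+4r\rho\rho')|f_1|^2dx\\
&\qquad+\Re\langle f_1,\ell(L_+f_1)r\rho'\rangle .
\end{align*}
Since $\rho$ increases, $|f_2(r)|\le\int_r^{2B}|Df_2|\,dr'$. This yields $\|f_2\|+\|\cA f_2\|\lesssim B\|Df_2\|$. Moreover $|\langle f_1,\cA F_2\rangle|\lesssim B\|f_1\|_{H^1_n}\|F_2\|$ and $\|\cA(\chi_B\rho)\|\lesssim B$. So \eqref{linvir} implies
\begin{equation}\label{fred}
\|f\|_*\lesssim\|\jap r^{-1/2}f_1\|+\|\jap r^{-2}f_2^\circ\|+B(\|F_1\|+\|F_2\|+|\beta|).
\end{equation}

Suppose that the proposition fails. Then there is a sequence with $\|f^k\|_*=1$ and $B_k(\|F_1^k\|+\|F_2^k\|+|\beta_k|)\to0$. By Lemma \ref{lemhardy}, $(f_2^k)^\circ$ is locally bounded in $H^1_n$. It is also pointwise $O(\log^{1/2}(2+r))$, by Cauchy--Schwarz. Along a subsequence, $(f_1^k,(f_2^k)^\circ)$ therefore converges, in the two weighted norms of \eqref{fred}, to a pair $(f_1,f_2)$ with
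\[
f_1\in H^1_n,\qquad Df_2\in L^2,\qquad\ell(f_2)=0 .
\]
By \eqref{fred}, this pair is not zero. Applying $\ell$ to the second equation shows that $i\lambda_k\ell(f_2^k)$ converges to some $\kappa\in\mathbb C$.

If $|\lambda_k|\to\infty$, dividing the equations by $\lambda_k$ gives $f_1=f_2=0$. So we may assume $\lambda_k\to\lambda$. Then, for $r>0$,
\[
L_-f_2=i\lambda f_1,\qquad L_+f_1=-i\lambda f_2-\kappa\rho .
\]
If $\lambda\ne0$, Lemma \ref{lemeig} applied to $(f_1,f_2+\kappa\rho/(i\lambda))$ shows that $f_1=0$ and that $f_2$ is a multiple of $\rho$. As $\ell(f_2)=0$, we get $f_2=0$.

If $\lambda=0$, then $r\rho Df_2$ is constant. This constant is zero because $Df_2\in L^2$, so again $f_2=0$. Testing the second equation against $g(\cdot/R)$ gives $|\kappa|R^2\lesssim R\|f_1\|$ for large $R$. Thus $\kappa=0$, and $L_+f_1=0$ forces $f_1=0$. Each case is a contradiction.
\end{proof}

\subsubsection*{Step 2: The virial estimate}

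\begin{proposition}\label{propvir}
There are $R_0\ge3$ and $C$ such that, for small $\e$ and for all $A\ge1$ and $T>0$,
\[
\int_0^T\!\!\int(1+r/A)^{-3/2}\,\mathsf e\,dx\,dt\le CA\e^2+C\int_0^T\!\!\int_{r\le2R_0}\mathsf e\,dx\,dt .
\]
\end{proposition}

\begin{proof}
Let $\omega=(1+r/A)^{-3/2}$, and define
\[
a(r)=\chi(r/R_0)\int_0^r\omega,\qquad b=\frac ar,\qquad Z=aM_r-\frac12bM,\qquad I=\int_0^\infty Zp\,dr .
\]
Hardy's inequality gives, for every nonincreasing weight $\varpi\ge0$,
\begin{equation}\label{hardyM}
\int_0^\infty\varpi\,\frac{M^2}{r^4}\,r\,dr\le\int_0^\infty\varpi\,\rho^4\eta^2\,r\,dr .
\end{equation}
Since $a\le2A$, it follows that $|I|\lesssim A\e^2$. Note also that $|M|\lesssim\e r$.

By \eqref{hydro}, $\dot I=I_1+I_2+I_3$, where
\[
I_1=\int(Z_tp+Z_rp^2)\,dr,\qquad I_2=\int Z_r\frac{M_r}r\,dr,\qquad I_3=\int mh_r\Big(\frac{Z_r}{mh}\Big)_rdr .
\]
With $d=a'+\frac12b+2a\rho'/\rho$, we have
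\[
Z_t=-2a(mh^2p)_r+bmh^2p,\qquad\frac{Z_r}{mh}=2ah_r+d\,\frac\eta h-\frac{b'M}{2mh}.
\]
Integrating by parts, and using $m'/m=1/r+2\rho'/\rho$, we obtain
\begin{align*}
I_1&=\int\Big[m\Big(a'(1+2\eta)+\frac12b\eta-2a\frac{\rho'}\rho\Big)-\frac12b'M\Big]p^2\,dr,\\
I_2&=\int\Big[\frac12a'\rho^4\eta^2r+\frac14\Big(\frac{b'}r\Big)'M^2\Big]dr,\\
I_3&=\int m\Big[\Big(a'-b-2a\frac{\rho'}\rho+d\,(1+h^{-2})\Big)h_r^2+d'\,\frac\eta h\,h_r-h_r\Big(\frac{b'M}{2mh}\Big)_r\Big]dr .
\end{align*}

For $r\ge2R_0$ we have $a'=\omega$ and $b=\int_0^1\omega(\tau r)d\tau$. This function is decreasing and convex, so $(b'/r)'\ge0$. Moreover, uniformly in $A$ and $R_0$,
\[
\omega+r|b'|+r^2|b''|+r|d'|\lesssim b\lesssim r^{1/2}\omega .
\]
In this region the sum of the three integrands is therefore at least
\[
r\omega\Big[\rho^2(p^2+3h_r^2)+\frac12\rho^4\eta^2\Big]-Crb\Big(|\eta|+\frac1r\Big)\Big(\mathsf e+\frac{M^2}{r^4}\Big).
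\]
The first bracket is at least $\mathsf e/2$. By \eqref{radsob}, $b(|\eta|+1/r)\lesssim(\e+R_0^{-1/2})\omega$.

For $R_0\le r\le2R_0$ the integrands are bounded by $C_{R_0}r(\mathsf e+M^2/r^4)$, uniformly in $A$. Using \eqref{hardyM}, we conclude that
\[
\dot I\ge\Big(\frac12-C\e-CR_0^{-1/2}\Big)\int_0^\infty\omega\,\mathsf e\,r\,dr-C_{R_0}\int_0^{2R_0}\mathsf e\,r\,dr .
\]
We fix $R_0$ large and integrate in time.
\end{proof}

\subsubsection*{Step 3: Modulation of the phase}
Let $B\ge2R_0$ and $T\geq3$. Define
\[
E_B(t)^2=\int_{r<3B}\mathsf e\,dx,\qquad J_B(t)^2=\int_{B<r<3B}\mathsf e\,dx,\qquad\mathcal L^2=\int_0^T\!\!\int_{r\le2R_0}\mathsf e\,dx\,dt .
\]
We measure the phase at distance $B$ from the vortex, by setting
\[
\gamma(t)=B^{-2}\int g(x/B)\varphi(t,x)\,dx,\qquad\tilde u=\rho(e^{-i\gamma}w-1).
\]
By \eqref{hydro} and one integration by parts, $|\dot\gamma|\lesssim B^{-1}J_B$. At some radius in $(2B,3B)$ we have $\varphi=\gamma$, and there $|e^{-i\gamma}w-1|=|h-1|\lesssim J_B$. Integrating from this radius, and using Lemma \ref{lemhardy}, we get
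\begin{equation}\label{tildeu}
\|\tilde u\|_{L^\infty(B<r<3B)}+\|\partial_r\tilde u\|_{L^2(B<r<3B)}\le CJ_B,\qquad\|\tilde u\|_{L^\infty(r<3B)}\le C_BE_B .
\end{equation}
Here and below, $C$ does not depend on $B$. The equation for $\tilde u$ is
\[
\partial_t\tilde u_1-L_-\tilde u_2=\Im\mathcal Q,\qquad\partial_t\tilde u_2+L_+\tilde u_1=-\dot\gamma\rho-\Re\mathcal Q,
\]
where $\mathcal Q=\dot\gamma\tilde u+\rho|\tilde u|^2+(2\rho\tilde u_1+|\tilde u|^2)\tilde u$.

Let $\vartheta(t)$ be a cutoff supported in $(0,T)$, equal to $1$ on $[1,T-1]$, with $|\vartheta'|\le C$. Apply Proposition \ref{proplin} to the Fourier transform in time of $f=\vartheta\chi_B(\tilde u_1,\tilde u_2)$, with $\beta$ the transform of $-\vartheta\dot\gamma$. By \eqref{tildeu}, the remaining source terms satisfy
\[
\|[\Delta,\chi_B]\tilde u\|\le CB^{-1}J_B,\qquad\|\chi_B\mathcal Q\|\le C_B\e E_B,\qquad\|\vartheta'\chi_B\tilde u\|_{L^2L^2}\le C_B\e .
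\]
Finally, $\rho|w_r|=|D\tilde u|$ and $\rho^2\eta=2\rho\tilde u_1+|\tilde u|^2$. Plancherel's theorem therefore gives
\begin{equation}\label{local}
\mathcal L\le C\|J_B\|_{L^2(0,T)}+C_B\e\|E_B\|_{L^2(0,T)}+C_B\e .
\end{equation}

\subsubsection*{Step 4: Conclusion}
Let $K$ be a large integer, $B_j=2R_03^j$ and $A=B_K$. By Proposition \ref{propvir},
\[
\int_0^T\!\!\int_{r<A}\mathsf e\,dx\,dt\le C(A\e^2+\mathcal L^2).
\]
The annuli $\{B_j<r<3B_j\}$, $0\le j<K$, are disjoint. So one of them satisfies $\|J_{B_j}\|^2_{L^2(0,T)}\le CK^{-1}(A\e^2+\mathcal L^2)$. With this choice of $B$, \eqref{local} becomes
\[
\mathcal L\le(CK^{-1/2}+C_K\e)\mathcal L+C_K\e .
\]
Fixing $K$ large and then $\e$ small, we obtain $\mathcal L\lesssim\e$ uniformly in $T$. Proposition \ref{propvir} with $A=1$ now gives Theorem \ref{thm3}. \qed

\subsection{Proof of Theorem \ref{thm2}}\label{sec32}
The hypothesis implies $\cE\lesssim\e^2$. Define $J(t)^2=\int\jap r^{-3/2}\mathsf e\,dx$. Theorem \ref{thm3} and conservation of energy give
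\begin{equation}\label{J}
\|J\|_{L^2_t\cap L^\infty_t}\lesssim\e .
\end{equation}

\subsubsection*{Step 1: The equation for the radiation}
We first fill in the core with a constant. Let
\[
c(t)=\int gw\,dx,\qquad\tilde w=\chi w+(1-\chi)c .
\]
From \eqref{eqw}, \eqref{radsob} and the Poincar\'e inequality,
\[
\|w-c\|_{L^\infty(1<r<3)}+\big||c|^2-1\big|+|\dot c|\lesssim J .
\]
The error $\tilde G=i\partial_t\tilde w+\Delta\tilde w-(|\tilde w|^2-1)\tilde w$ is
\[
\tilde G=\chi\Big(\rho^2\eta w-2\frac{\rho'}\rho w_r\Big)+i(1-\chi)\dot c+2\chi'w_r+(w-c)\Delta\chi-(|\tilde w|^2-1)\tilde w .
\]
For $r\ge2$ it equals $(\rho^2-1)\eta w-2(\rho'/\rho)w_r=O(r^{-2}\mathsf e^{1/2})$. Hence $\|\jap r^{5/4}\tilde G\|\lesssim J$.

The mass lost in this operation is
\[
\mu(t)=\int\big[\rho^2\eta-(|\tilde w|^2-1)\big]dx .
\]
The integrand is $(\rho^2-1)\eta$ for $r\ge2$, so $|\mu|\lesssim J$. Now compare the two mass balances
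\begin{equation}\label{mass}
\begin{aligned}
\partial_t(\rho^2\eta)&=-2\dv\big(\rho^2\Im(\bar w\nabla w)\big),\\
\partial_t|\tilde w|^2&=-2\dv\Im(\overline{\tilde w}\nabla\tilde w)+2\Im(\overline{\tilde w}\tilde G).
\end{aligned}
\end{equation}
The currents differ by $O(r^{-2}|w_r|)$ for large $r$, so their difference has no flux at infinity. Thus $\dot\mu=-2\int\Im(\overline{\tilde w}\tilde G)\,dx=O(J)$.

We put the missing mass back inside the core. The function $g_0=16g(4\,\cdot)$ has integral $1$, and $\tilde w=c$ on its support. Define $v$ by
\[
1+v=\tilde w\,\big(1+\mu g_0/|c|^2\big)^{1/2}.
\]
Equivalently,
\begin{equation}\label{vu}
v=\chi u/\rho+(1-\chi)(c-1)+\varsigma,\qquad\varsigma=c\big[(1+\mu g_0/|c|^2)^{1/2}-1\big].
\end{equation}
The function $\varsigma$ is supported in $r<1$, and $\|\varsigma\|_{C^2}+\|\partial_t\varsigma\|_{L^\infty}\lesssim J$. So $v$ solves \eqref{forced} with a source $G$ such that
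\begin{equation}\label{vG}
\|\jap r^{5/4}G\|+\|\jap r^{-3/4}\nabla v\|\lesssim J,\qquad\|\nabla v\|\lesssim\e,\qquad|v|\le3 .
\end{equation}
By construction, $\int[(|1+v|^2-1)-\rho^2\eta]\,dx=0$ for all $t$. Differentiating this identity as in \eqref{mass} gives exactly \eqref{hyp2}. Finally, \eqref{vu} shows that $v\in C([0,\infty);H^1)$ and $\|v(0)\|_{H^1\cap L^{7/6}}\lesssim\e$. In view of \eqref{J}, all the results of Section \ref{sec2} apply to $v$.

\subsubsection*{Step 2: Global bounds}
We have $c-1=\langle v,g\rangle$. By \eqref{boot} and Proposition \ref{propW}, the function $\tilde J=J+|c-1|$ is $O(\e)$ in $L^2_t\cap L^\infty_t$. Lemma \ref{lemhardy} and \eqref{vG} give
\begin{equation}\label{uJ}
\|u\|_{H^1_n(r<3)}+\|u\|_{L^\infty(r<3)}\lesssim\tilde J,\qquad|v|\lesssim\jap r^{3/4}\tilde J,\qquad\|\jap r^{-2}v\|\lesssim\tilde J .
\end{equation}
Also $r|v(r)|^3\lesssim\|v\|_{L^4}^2\|\nabla v\|$, and $u=\rho v$ for $r\ge2$. Therefore
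\begin{equation}\label{udecay}
|u|+|v|\lesssim\e\jap r^{-1/3}.
\end{equation}
The bounds \eqref{main1} follow from \eqref{boot}, \eqref{vG}, \eqref{uJ} and \eqref{udecay}.

\subsubsection*{Step 3: High frequencies}
Call a family $f(t)$, $t\ge0$, \emph{tight} if it is bounded in $L^2$ and $\sup_t\|P_{>N}f(t)\|\to0$ as $N\to\infty$. For a bounded family this is equivalent to equicontinuity under translations in $L^2$. Hence tightness is preserved under multiplication by a fixed bounded Lipschitz function. Families bounded in $H^1$ are tight.

\begin{lemma}\label{lemtight}
The families $\nabla(\psi-\Psi)$ and $\nabla z$ are tight.
\end{lemma}

\begin{proof}
Let $\Delta_n=\Delta-n^2r^{-2}$. The equation for $u$ is
\[
i\partial_tu+\Delta_nu-2u_1=\mathcal R:=(\rho^2-1)u+(2\rho u_1+|u|^2)(\rho+u)-2u_1 .
\]
Set $y=u-\chi W$, so that $y(0)\in H^1_n$. By \eqref{eqW},
\[
i\partial_ty+\Delta_ny-2y_1=F:=F'+F'',
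\]
where $F'=-2\chi'\partial_rW$ and
\[
F''=\mathcal R-\chi N(v)+2i\chi\Lambda\Im(\bar vG)+(n^2r^{-2}\chi-\Delta\chi)W .
\]
By Proposition \ref{propW}, $F'$ belongs to $L^2H^{1/2}$, and it is supported in $1\le r\le2$. We claim that
\begin{equation}\label{Fpp}
\jap r\big(|\partial_rF''|+|F''|/r\big)\in L^2L^2 .
\end{equation}
For the terms with $W$ this is Proposition \ref{propW}. For the term with $G$ it follows from \eqref{vG} and the exponential decay of the kernel of $\Lambda$.

It remains to consider $\mathcal R-\chi N(v)$. In $r\le2$ we use \eqref{vG}, \eqref{uJ} and the boundedness of $u$ and $v$. In $r\ge2$ we have $u=\rho v$, so $\mathcal R-N(v)$ is a polynomial in $v,\bar v$ without constant term. Its coefficients are $O(r^{-2})$, with derivatives $O(r^{-3})$. Its contribution to \eqref{Fpp} is thus $O(r^{-1}|\partial_rv|+r^{-2}|v|)$, whose $L^2$ norm is $O(\tilde J)$. This proves \eqref{Fpp}.

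The functions $Z_\pm=y_1e^{in\theta}\pm iU(y_2e^{in\theta})$ solve, on the whole plane,
\[
\partial_tZ_\pm\pm iHZ_\pm=F_2e^{in\theta}\mp iU(F_1e^{in\theta}).
\]
We estimate $\sup_t\|P_{>N}\nabla Z_\pm\|$ by Duhamel's formula. The contribution of the data tends to $0$ as $N\to\infty$. That of $F''$ is $O(N^{-1/2})$, by \eqref{Fpp} and \eqref{kato} with $\sigma=0$. For $F'$, we approximate it in $L^2H^{1/2}$ by functions in $L^2H^1$ supported in a fixed annulus. We use \eqref{kato} with $\sigma=1/2$ for the error and with $\sigma=1$ for the approximation. This contribution also tends to $0$. Hence $\sup_t\|P_{>N}\nabla(ye^{in\theta})\|\to0$.

By \eqref{boot}, $e^{itH}z^\flat(t)$ is continuous in $\cH^1$ and has a limit, so its range is relatively compact. Moreover $q$ is bounded in $H^2$. Thus $\nabla W$ is tight and $W$ is bounded in $L^4$. Then $W\nabla(\chi e^{in\theta})$ is bounded in $H^1$, and $\nabla(\chi We^{in\theta})$ is tight. Since $\psi-\Psi=(y+\chi W)e^{in\theta}$, the first assertion follows.

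In \eqref{vu} we have $\chi u/\rho=(\chi/\Psi)(\psi-\Psi)$, and $(\psi-\Psi)\nabla(\chi/\Psi)$ is bounded in $H^1$ by \eqref{main1} and \eqref{udecay}. The other terms of \eqref{vu} are bounded in $H^2$. So $\nabla v$ is tight, and so is $\nabla z=\nabla(\bU v+q)$.
\end{proof}

\subsubsection*{Step 4: Conclusion}
By Lemma \ref{lemtight} and \eqref{main1}, the family $\psi(t)-\Psi$ is relatively compact in $H^1_{\rm loc}$. Its pairing with any test function is Lipschitz in time by the equation, and square integrable by \eqref{main1}. This pairing therefore tends to zero. Consequently $\psi(t)-\Psi\to0$ in $H^1_{\rm loc}$. By Lemma \ref{lemhardy} the convergence is also locally uniform. With \eqref{udecay}, this gives
\begin{equation}\label{uzero}
\|u(t)\|_{L^\infty}+\|u(t)/r\|\longrightarrow0 .
\end{equation}

By Theorem \ref{thm1} and Lemma \ref{lemtight}, $e^{itH}z(t)$ converges in $\cH^1$ to some $z_+$. Let $v_+=\bU^{-1}e^{-itH}z_+$. Then $v_+(t)\to0$ in $L^4$. Indeed, this follows by stationary phase if $\hat z_+\in C_c^\infty(\R^2\setminus\{0\})$, and in general by density. Since
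\[
v-v_+=\bU^{-1}(z-e^{-itH}z_+)-q,
\]
we find $\|v\|_{L^4}\le o(1)+C\e\|v\|_{L^4}$. Therefore $\|v\|_{L^4}\to0$, $\|q\|_{H^2}\to0$, and
\[
\|\nabla(v-v_+)\|+\|\Re(v-v_+)\|\longrightarrow0 .
\]

Finally we return from $v$ to $u$. Both tend to zero uniformly and in $H^1_{\rm loc}$, by \eqref{uzero} and \eqref{vu}. For $r\ge2$,
\[
u-v=(\rho-1)v,\qquad|\psi|^2-|\Psi|^2-2v_1=2(\rho^2-1)v_1+\rho^2|v|^2 .
\]
The decay of $1-\rho$, the bound on $\|\nabla v\|$ and the convergence $\|v\|_{L^4}\to0$ now give \eqref{main2}. The energy identity follows by letting $t\to\infty$ in
\[
\cE=\|\partial_ru-(\rho'/\rho)u\|^2+\tfrac12\big\||\psi|^2-|\Psi|^2\big\|^2,
\]
using \eqref{main2}, \eqref{uzero} and conservation of energy for \eqref{lin}. Theorem \ref{thm2} is proved. \qed

\appendix
\section{Auxiliary Lemmas}

Let $\cH$ be $L^2$ or one of the spaces $\cH^\sigma$; it is omitted from the notation when it is $L^2$. For a function $z(t)$ with profile $f(t)=e^{itH}z(t)$, set
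\[
\|z\|_{\cV^p(\cH)}=\sup_t\|f(t)\|_\cH+\sup_{t_0<\dots<t_K}\Big(\sum_k\|f(t_{k+1})-f(t_k)\|_\cH^p\Big)^{1/p}.
\]
A $\cU^p(\cH)$ atom is a finite sum $\sum_k\mathbf 1_{[t_k,t_{k+1})}(t)e^{-itH}\phi_k$ with $\sum\|\phi_k\|_\cH^p\le1$; the last endpoint may be $+\infty$. The norm of $z$ in $\cU^p(\cH)$ is the infimum of $\sum|c_j|$ over all representations of $z$ as a series of atoms with coefficients $c_j$. Functions on $[0,T)$ are extended by zero.

Fix a Schwartz function $\vartheta_0$ of integral one, with Fourier transform supported in $[-1,1]$. The operator $Q_{\le\Omega}$ convolves the profile with $\Omega\vartheta_0(\Omega t)$, and $Q_{>\Omega}=1-Q_{\le\Omega}$.

\begin{lemma}\label{lemUV}
Let $1<p<\infty$ and $0<T\le\infty$.
\begin{itemize}
\item[(i)] If $p<\tilde p<\infty$ and $z$ is continuous on $[0,T)$, then $\|z\|_{\cU^{\tilde p}(\cH)}\lesssim\|z\|_{\cV^p(\cH)}$.
\item[(ii)] Let $\mathcal Y$ be a spatial seminorm and $\tilde p\ge p$. An estimate $\|e^{-itH}f\|_{L^{\tilde p}\mathcal Y}\le C\|f\|_\cH$ implies $\|z\|_{L^{\tilde p}\mathcal Y}\le C\|z\|_{\cU^p(\cH)}$.
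\item[(iii)] For $F\in L^1((0,T);L^2)$, we have
\[
\Big\|\int_0^te^{-i(t-t')H}F\,dt'\Big\|_{\cV^{p'}}\lesssim\sup_\phi\Big|\int_0^T\langle F,\phi\rangle dt\Big|,
\]
where $\phi$ runs over $\cU^p$ atoms, which may be taken radial if $F$ is radial.
\item[(iv)] We have $\|Q_{>\Omega}z\|_{L^pL^2}\lesssim\Omega^{-1/p}\|z\|_{\cU^p}$. The conclusion of {\rm(ii)} also holds, up to a constant, with $Q_{\le\Omega}z$ on the left.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is \cite[Corollary 2.6]{HHK}. Part (ii) is immediate for atoms, and (iii) is the duality between $\ell^p$ and $\ell^{p'}$. For (iv), the profile of an atom satisfies $\|f(\cdot+\tau)-f\|_{L^pL^2}\lesssim|\tau|^{1/p}$, and translating a profile in time preserves the $\cU^p$ norm. Both claims follow from Minkowski's inequality.
\end{proof}

\begin{lemma}\label{lemhardy}
Let $R\ge3$ and $1\le r_0\le R$. For radial $f$ with $\rho f\in H^1_n(r<R)$,
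\[
\|\rho f\|_{H^1_n(r<R)}+\|\rho f\|_{L^\infty(r<R)}\le C_R\big(\|\rho\,\partial_rf\|_{L^2(r<R)}+|f(r_0)|\big).
\]
The same holds with $|\int gf\,dx|$ in place of $|f(r_0)|$.
\end{lemma}

\begin{proof}
On $[1,R]$ this is the fundamental theorem of calculus. On $(0,1)$ we have $\rho\sim r^n$ and $\rho'\lesssim\rho/r$, so the $H^1_n$ bound is Hardy's inequality in the unit ball of $\R^{2n+2}$. For the $L^\infty$ bound, Cauchy--Schwarz gives $|f(r)-f(1)|\lesssim r^{-n}\|\rho\,\partial_rf\|_{L^2(r<1)}$.
\end{proof}

The last lemma excludes embedded eigenvalues. This fact is due to Collot, Germain and Pacherie \cite{CGP}. We include a proof of the form we need, valid for all $n$.

\begin{lemma}\label{lemeig}
Let $\lambda\in\R\setminus\{0\}$. Suppose that the complex functions $f_1,f_2$ satisfy $L_-f_2=i\lambda f_1$ and $L_+f_1=-i\lambda f_2$ for $r>0$, with $f_1,Df_2\in L^2(\R^2)$. Then $f_1=f_2=0$.
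\end{lemma}

\begin{proof}
The functions $\alpha=f_1$ and $\beta=i\operatorname{sign}(\lambda)f_2$ solve the real system
\[
L_+\alpha=-|\lambda|\beta,\qquad L_-\beta=-|\lambda|\alpha.
\]
For $r^{1/2}(\alpha,\beta)$ this is an $O(r^{-2})$ perturbation of a system with constant coefficients. The four characteristic roots are distinct and satisfy $\varkappa^2=1\pm\sqrt{1+\lambda^2}$, and the corresponding modes have $\beta=|\lambda|\varkappa^{-2}\alpha$. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL}, there is a basis of solutions which, with their derivatives, are asymptotic to these four modes.

Since $\alpha\in L^2$, our solution is a multiple of the exponentially decaying one. If it is nonzero, we may normalize it so that $\alpha$ and $\beta$ are real, and positive for large $r$. Let $(r_0,\infty)$ be the largest interval on which both are positive. There, with $m=r\rho^2$,
\[
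\big(m(\alpha/\rho)'\big)'=r\rho\,(2\rho^2\alpha+|\lambda|\beta)>0,\qquad\big(m(\beta/\rho)'\big)'=|\lambda|r\rho\,\alpha>0 .
\]
The functions $m(\alpha/\rho)'$ and $m(\beta/\rho)'$ vanish at infinity, so they are negative on $(r_0,\infty)$. Then $\alpha/\rho$ and $\beta/\rho$ are decreasing, which forces $r_0=0$. Furthermore $r\rho D\beta=m(\beta/\rho)'\le-c<0$ near $r=0$. This contradicts $D\beta\in L^2$.
\end{proof}

\end{document}
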